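\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{fact}[subsection]{Fact}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
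\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\LFS}{\cL_{\mathrm{FS}}}
\newcommand{\LGS}{\cL_{\mathrm{GS}}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\spin}{\mathrm{spin}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Fargues--Scholze parameters for $G_2$]{The Fargues--Scholze parameterization of representations of $p$-adic $G_2$}
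\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be any finite extension of $\QQ_p$. We prove that the Fargues--Scholze parameter of every irreducible smooth representation of $G_2(K)$ is the semisimplification of its Gan--Savin parameter. In particular, excursion operators give a purely local construction of the Harris--Khare--Thorne bijection between generic supercuspidal representations and irreducible homomorphisms $W_K\to G_2(\CC)$. The main step is a compatibility between Fargues--Scholze parameters and the theta correspondence for $G_2\times Sp(6)\subset E_7$. To prove it, we use a perverse sheaf on the stack of $E_7$-bundles over $\PP^1$ to construct cohomology classes on spaces of $p$-adic shtukas.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This article identifies the Langlands parameterization of $p$-adic $G_2$ with the one that comes from the geometry of the Fargues--Fontaine curve. Let $K$ be a finite extension of $\QQ_p$. Harris, Khare and Thorne \cite{HKT} constructed a bijection
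\[ \cL_g:\cA^0_g(G_2,K)\longrightarrow \cG^0(G_2,K) \]
between generic supercuspidal representations of $G_2(K)$ and irreducible parameters $W_K\to G_2(\CC)$. Gan and Savin \cite{GS23b} extended it to a local Langlands correspondence $\LGS$ for all irreducible representations. Both maps are defined by lifting to classical groups, and both need global arguments. Fargues and Scholze \cite{FS}, on the other hand, attach a semisimple parameter $\LFS(\pi)$ to an irreducible representation $\pi$ of any reductive group, using only the cohomology of local shtukas. Our main result (Theorem \ref{main}) is the equality
\[ \LFS(\pi)=\LGS(\pi)^{ss} \]
for \emph{every} irreducible smooth representation $\pi$ of $G_2(K)$, with no restriction on $p$ or on $K$. In particular $\cL_g$ is the restriction of $\LFS$. This answers a question raised in \cite[\S 1.4]{GS23b}.

As Gan and Savin point out there, the methods used for classical groups do not apply directly, because $G_2$ has no Shimura variety. We show instead that excursion operators respect the exceptional theta correspondence (Theorem \ref{theta}). Let $\Pi$ be the minimal representation of $E_7(K)$. Savin and Woodbury \cite{SWo} proved that the spherical Hecke operators of $G_2$ and $Sp(6)$ attached to the $7$-dimensional representations of the dual groups agree on the spherical vector of $\Pi$. This vector generates $\Pi$ under $E_7(K)$. A geometric version of their identity can therefore control all the representations of $G_2\times Sp(6)$ that occur in $\Pi$, however ramified they are.

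The argument has three steps. In \S\ref{sec_minimal} we work in characteristic $p$, where the spherical vector is, up to an additive constant, the trace function of a pure sheaf on a stack of $E_7$-bundles over $\PP^1$. The decomposition theorem turns the identity of functions into an isomorphism of complexes, from which we extract a relation between morphisms on the affine Grassmannian. In \S\ref{sec_classes} we move this relation to mixed characteristic, and use a trace of Frobenius to construct cohomology classes on spaces of local $E_7$-shtukas. In \S\ref{sec_theta} we apply the relation to Hecke operators on the Fargues--Fontaine curve. The cohomology classes ensure that what we obtain is a statement about $\Pi$. The last two sections of the proof, \S\S\ref{sec_sp6}--\ref{sec_comparison}, combine this with known results on Shimura varieties for $GSp(6)$ and on stability.

We briefly describe what was known. Takanashi \cite{Ta} proved the endoscopic character identities for $\LGS$, and completed the description of its fibres when $p=3$. The comparison with $\LFS$ is known for $GL(n)$ \cite{FS}, and for $GSp(4)$ and unitary and orthogonal groups by work of Hamann \cite{Ham}, Bertoloni Meli--Hamann--Nguyen, Peng, and Daniels--van Hoften--Kim--Zhang \cite{DHKZ2}. Our \S\S\ref{sec_sp6}--\ref{sec_comparison} follow the strategy of these authors. Cotner and Feng \cite{CF} compare $\LFS$ with Kaletha's parameters for tame supercuspidal representations of general groups. That is a comparison with a different correspondence, and it does not reach the wild representations of $G_2$ for $p=2,3$.

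Several ideas in the local argument have earlier sources. The sheaf of \S\ref{sec_minimal} is the analogue for $E_7$ of the minimal automorphic sheaf in genus zero of V.~Lafforgue and Lysenko \cite{LL}, and the Hecke property of classical geometric theta lifts is due to Lysenko \cite{Ly}. Proposition \ref{trace} is a concrete instance of the categorical trace of Frobenius, as developed by Zhu \cite{Zh25}. Ichino and Prasanna \cite{IP} obtained Tate classes on products of Shimura varieties by restricting non-tempered cohomology classes from a larger group, and \S\ref{sec_theta} can be seen as a local counterpart of their construction.

The results of \cite{A,GS23b,KS,Ta} quoted in \S\S\ref{sec_sp6}--\ref{sec_comparison}, including the definition of $\LGS$, rest on the stabilization of the twisted trace formula. See the introduction of \cite{Ta} for the status of the weighted fundamental lemma that it requires. Sections \ref{sec_minimal}--\ref{sec_theta} do not depend on these results.

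\subsection*{Notation}

We write $\cO$ for the ring of integers of $K$, $\varpi$ for a uniformizer, $\FF_q$ for the residue field, $k$ for $\overline{\FF}_q$, and $C$ for a completed algebraic closure of $K$. We fix a prime $\ell\neq p$ and identify $\Lambda=\overline{\QQ}_\ell$ with $\CC$. For a parameter $\phi$ on $W_K\times SL(2,\CC)$, we set $\phi^{ss}(w)=\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$. The $7$-dimensional representations of $G_2$ and $SO(7)$ are denoted $r_7$ and $\std$.

By \cite[Theorem I.9.6]{FS}, $\LFS$ is compatible with normalized parabolic induction, products, restriction of scalars, and restriction along homomorphisms inducing an isomorphism of adjoint groups. For $GL(n)$ it is the semisimplification of the usual correspondence. We use these properties freely.

On a stack defined over $\FF_q$, complexes have coefficients in $\Lambda$ and carry Weil structures. Cohomology and $\Hom$ are computed over $k$, so the geometric Frobenius $\Fr$ acts on them. If $M$ is a finite-dimensional Frobenius module, $M_0$ denotes the sum of its generalized eigenspaces of weight $0$. We extend this notation to inverse limits of such modules. We put $\cX\langle n\rangle=\cX[2n](n)$, and write $\DD$ for Verdier duality. For weights and the decomposition theorem on stacks we refer to \cite{Sun}.

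\section{The minimal representation and bundles on $\PP^1$}\label{sec_minimal}

Let $E$ be the split simply connected group of type $E_7$ over $\ZZ$, and let
\[ \iota: H=G_2\times Sp(6)\hookrightarrow E \]
be the usual dual pair, with the integral structure given by a maximal order in the split octonions (see \cite{SWo} or the appendix to \cite{HKT}). Let $V_1,V_2$ be the representations $r_7$ and $\std$ of $\widehat H=G_2\times SO(7)$, \emph{in either order}. Let $h_1,h_2$ be the corresponding elements of the spherical Hecke algebra of $H$.

We write $\Pi$ for the minimal representation of the adjoint group $E_7(K)$, pulled back to $E(K)$. The Iwahori--Hecke algebra of $E$ has generators $\sT_j$ indexed by the nodes $0,\dots,7$ of the affine Dynkin diagram, where $0$ is the affine node.

\begin{fact}\label{minimal}
\begin{enumerate}
\item \textup{(\cite{Sa,GS05})} The representation $\Pi$ is irreducible and spherical. Its Satake parameter is the image of $\mathrm{diag}(q^{1/2},q^{-1/2})$ under the subregular homomorphism $SL(2)\to\widehat E$. Its Iwahori-fixed vectors form the reflection representation, which has a basis $(e_j)$ such that $\sT_je_j=-e_j$, $\sT_ie_j=qe_j+q^{1/2}e_i$ if $i$ and $j$ are adjacent, and $\sT_ie_j=qe_j$ otherwise.
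\item \textup{(\cite{Lu})} The twist of the reflection representation by the involution $\sT_j\mapsto -q\sT_j^{-1}$ is square integrable.
\item \textup{(\cite[Theorem 1.1]{SWo})} The spherical vector $v_0\in\Pi$ satisfies $h_1v_0=h_2v_0$.
\end{enumerate}
\end{fact}

Let $\Omega(g)=\langle gv_0,v_0^\vee\rangle$ be the spherical function of $\Pi$, with $\Omega(1)=1$, and let $\chi$ be the corresponding character of the spherical Hecke algebra of $E$. In terms of the Cartan decomposition, both depend on $K$ only through $q$.

\subsection{Even complexes}

In the rest of this section loop groups are formed with $\FF_q((t))$. Let $G$ be one of $H$, $E$, $E\times E$, and put $\Hk_G=L^+G\backslash\Gr_G$. As usual, $L^+G$ is replaced by a sufficiently large finite-dimensional quotient when we work with complexes of bounded support. Let $IC_\lambda$ be the intersection complex of a Schubert variety, normalized to be perverse on $\Gr_G$ and pure of weight $0$, and let $\delta=IC_0$.

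An \emph{even complex} is a finite direct sum of complexes $IC_\lambda\langle n\rangle$. Since $G$ is simply connected, its stalks and costalks lie in even degrees. Even complexes form a rigid monoidal category $\bP_G$ under convolution, and we write $\cF^\dagger$ for the dual of $\cF$. Let $\cF_1,\cF_2\in\bP_H$ correspond to $V_1,V_2$. Their trace functions are $h_1,h_2$.

Let $\bD$ be the category of finite direct sums of the complexes $\cF*\cP$ on $L^+H\backslash\Gr_E$, with $\cF\in\bP_H$ and $\cP\in\bP_E$. We abbreviate $\cF*\delta=\iota_*\cF$ to $\cF$, and $\delta*\cP$ to $\cP$. By rigidity,
\begin{equation}\label{adj}
\Ext^*(\cF*\cP,\cF'*\cP')=\Ext^*_{\Hk_H}\bigl(\iota^*(\cP*\cP'^\dagger),\cF^\dagger*\cF'\bigr).
\end{equation}

\begin{lemma}\label{tate}
If $\cX,\cX'$ both belong to $\bP_G$, or both belong to $\bD$, then $\Ext^n(\cX,\cX')=0$ for odd $n$, and $\Fr$ acts trivially on $\Hom(\cX,\cX')$.
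\end{lemma}

\begin{proof}
We treat $\bD$. The proof for $\bP_G$ is the same, with $\iota$ replaced by the identity. By \eqref{adj} it is enough to consider $\Ext^*(\cP,\cF)$. Let $T$ be a split maximal torus of $H$. Filtering by the Schubert cells of $\Gr_H$, and using the parity of stalks and costalks, we see that $\Ext^*(\cP,\cF)$ is concentrated in even degrees. We also see that it embeds in its $T$-equivariant analogue, which is free over $H^*(BT)$.

No root of $E$ is trivial on $T$, so the $T$-fixed points in $\Gr_E$ are isolated. By the localization theorem, $\Ext^*(\cP,\cF)$ therefore embeds in $\Hom(H^*_T(\cP),H^*_T(\cF))$. Finally, $\Fr$ acts on $H^{2n}_T$ of an even complex by $q^n$. Indeed $H^*_T(IC_\lambda)$ is, up to a shift $\langle m\rangle$, a subquotient of the equivariant cohomology of a Demazure variety, which is spanned by algebraic classes.
\end{proof}

\begin{lemma}\label{resolution}
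Let $\cY\subset\Hk_G$ be a closed substack with finitely many points, and let $\cK$ be a bounded constructible complex on $\cY$ with the following property:
\begin{itemize}
\item[$(*)$] for every even complex $\cQ$ on $\cY$, we have $\Ext^1(\cQ,\cK)=0$, and $\Fr$ acts trivially on $\Hom(\cQ,\cK)$.
\end{itemize}
Then there are even complexes $\cR_0,\cR_1$ on $\cY$, and Frobenius-invariant maps $\cR_1\xrightarrow{\partial}\cR_0\xrightarrow{\epsilon}\cK$ with $\epsilon\partial=0$, such that
\[ \Xi(\cR_1)_0\to\Xi(\cR_0)_0\to\Xi(\cK)_0\to0 \]
is exact for every cohomological functor $\Xi$ which takes complexes of weights $\geq1$ to Frobenius modules of weights $\geq 1$.
\end{lemma}

\begin{proof}
We first show that $(*)$ forces $\cK$ to have weights $\geq0$. Let $x:\Spec\FF_q\to\cY$ be a point. The complex $x_!\Lambda$ has weights $\leq0$. As stabilizers are connected, it is a successive extension of complexes $IC_\lambda[n]\otimes N$, with $N$ a one-dimensional Frobenius module of weight $\leq-n$. By $(*)$, $H^m(x^!\cK)=\Ext^m(x_!\Lambda,\cK)$ has weights $\geq m$, as required.

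Each $\Ext^*(IC_\lambda,\cK)$ is finitely generated over $H^*(BG)$. A choice of homogeneous generators gives a map $\epsilon:\cR_0\to\cK$ which is surjective on $\Ext^*(\cQ,-)$ for all even $\cQ$ on $\cY$. By Lemma \ref{tate}, its fibre $\cK_1$ again satisfies $(*)$. In the same way we obtain $\cR_1\to\cK_1$, with fibre $\cK_2$ satisfying $(*)$. Now $\cK_1[1]$ and $\cK_2[1]$ have weights $\geq1$, and the assertion follows from the long exact sequences.
\end{proof}

\subsection{The minimal sheaf}

Let $\cB$ be the stack of $E$-bundles on $\PP^1_{\FF_q}$ with a Borel reduction at $\infty$. We have
\[ \cB(\FF_q)=I^-\backslash E(\FF_q((t)))/E(\FF_q[[t]]), \]
where $I^-\subset E(\FF_q[t^{-1}])$ is the opposite Iwahori subgroup. Let $\cM$ be the intersection complex of the divisor of non-trivial bundles, normalized so that its generic stalk is $\Lambda$ in degree $0$. It is pure of weight $0$. We shift the perverse $t$-structure so that $\cM$ is perverse.

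\begin{prop}\label{functions}
Let $m$ be the trace function of $\cM$ over any finite extension of $\FF_q$.
\begin{enumerate}
\item For $h$ in the spherical Hecke algebra of $E$, the function $hm-\chi(h)m$ is constant.
\item We have $h_1m=h_2m$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $q$ is arbitrary, we may work over $\FF_q$. Add a Borel reduction at $0$. The points of the resulting stack are indexed by the elements $w$ of the affine Weyl group. The point $w$ has codimension equal to the length $l(w)$, its closure consists of the $y\geq w$, and its automorphism group is an extension of a split maximal torus by a connected unipotent group of dimension $l(w)$ (see e.g.\ \cite{Yun}). Let $\cI_w$ be the intersection complex of the closure of $w$, with stalk $\Lambda$ in degree $0$ at $w$. Its stalk at $y>w$ lies in degrees $<l(y)-l(w)$.

Let $p_j$ be the $\PP^1$-fibration that relaxes the level structure at $0$ to the parahoric of type $j$. On functions, $p_j^*p_{j*}=\sT_j+1$. If $ys_j>y$, the fibre of $p_j$ through $y$ consists of an affine line lying over $y$ and a point lying over $ys_j$.

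The affine Dynkin diagram is a tree. Let $w(j)=s_0\cdots s_j$ be the product along the path from $0$ to $j$, and for $j\neq0$ let $j^-$ be the node preceding $j$ on this path. The only right descent of $w(j)$ is $s_j$, so $\cI_{w(j)}$ is a pullback along $p_i$ for every $i\neq j$. In particular $\cI_{w(0)}$ is the pullback of $\cM$. We claim that the trace functions $m_j$ of the $\cI_{w(j)}$ satisfy
\begin{equation}\label{graph}
\sT_im_j=qm_j\quad(i\neq j),\qquad (\sT_j+1)m_j=m_{j^-}+q\sum_{i^-=j}m_i,
\end{equation}
where $m_{0^-}=1$. The first relation is clear.

For the second, put $w=w(j)$, $s=s_j$, $\cJ=\cI_w$ and $\cN=p_j^*p_{j*}\cJ$. If $ys>y$, then $\cN_{ys}\cong\cN_y$, and there is a triangle of stalks
\[ \cJ_y\langle-1\rangle\to\cN_y\to\cJ_{ys}. \]
Hence $\cN_y$ lies in degrees $\leq n_y:=l(y)-l(w)+1$. The complex $\cN$ is pure, and it is self-dual with the same shift as $\cI_{ws}$. So it is geometrically a direct sum of complexes $\cI_y[-n_y]$ with $ys>y$, and the multiplicity spaces are the $H^{n_y}(\cN_y)$.

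For $y=ws$ this space is $\Lambda$. For any other $y$ it is the cokernel of
\[ H^{n_y-1}(\cJ_{ys})\to H^{n_y-2}(\cJ_y)(-1), \]
so it vanishes unless $y>w$. In that case choose $i$ with $ys_i<y$. Then $i\neq j$, so $\cJ_y\cong\cJ_{ys_i}$, and $H^{n_y-2}(\cJ_y)=0$ unless $ys_i=w$. The conditions $y=ws_i>w$ and $ys>y$ say exactly that $y=w(i)$ with $i^-=j$. For such $y$ we have $n_y=2$ and $\cJ_y=\Lambda$. Moreover $H^1(\cJ_{ys})=H^1(\cJ_{yss_i})=0$, because $l(yss_i)=l(w)+1$. The multiplicity space is thus $\Lambda(-1)$, and \eqref{graph} follows.

By \eqref{graph}, the functions $e_j=q^{l(w(j))/2}(\sT_j-q)m_j$ satisfy the relations of Fact \ref{minimal}(i). Modulo constants, they are obtained from the $q^{l(w(j))/2}m_j$ by the matrix $q^{1/2}A-(q+1)$, where $A$ is the adjacency matrix of the diagram. This matrix is invertible, since $A$ has spectral radius $2$. Hence the $e_j$ span a copy $R$ of the reflection representation, and $m=m_0$ is the sum of a constant and a spherical vector $m'\in R$. This proves (i).

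If $e\in R$ and $ws_j>w$, then $e(ws_j)=(q\sT_j^{-1}e)(w)$. So $w\mapsto(-1)^{l(w)}e(w)$ is a matrix coefficient of the module in Fact \ref{minimal}(ii), and $\sum_wq^{-l(w)}|e(w)|^2<\infty$. Thus $m'$ lies in $L^2(I^-\backslash E(\FF_q((t))))$, and
\[ \|(h_1-h_2)m'\|^2=\|m'\|^2\sum_\lambda c_\lambda\,\Omega(\iota\lambda(\varpi)). \]
Here $\lambda$ runs over the dominant coweights of $H$, and $c_\lambda$ is the integral of $(h_1-h_2)^**(h_1-h_2)$ over the double coset of $\lambda$. The numbers $c_\lambda$ depend only on $q$, so we may evaluate the sum over the $p$-adic field $K$. There it vanishes by Fact \ref{minimal}(iii). Finally, $h_1$ and $h_2$ both act on constants by $q^{-3}+q^{-2}+\dots+q^3$. This proves (ii).
\end{proof}

Let $\cB_H\to\cB$ classify reductions of the bundle to $H$ over the formal disc at $0$. As before, each complex we consider on $\cB_H$ comes from a finite order neighbourhood of $0$. Hecke modifications at $0$ define complexes $\cP*\cM$ on $\cB$ for $\cP\in\bP_E$, and $\cX*\cM$ on $\cB_H$ for $\cX\in\bD$. They are pure of weight $0$. These stacks are increasing unions of open substacks of finite type, and $\Hom$ is the inverse limit of the finite-dimensional spaces computed on these substacks.

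\begin{corollary}\label{iso}
There are mutually inverse morphisms of weight $0$
\[ a:\cF_1*\cM\to\cF_2*\cM,\qquad b:\cF_2*\cM\to\cF_1*\cM. \]
\end{corollary}

\begin{proof}
The two complexes are pure of weight $0$, and by Proposition \ref{functions}(ii) they have the same trace function over every finite extension of $\FF_q$. By the Chebotarev density theorem they have the same class in the Grothendieck group, and by purity they have the same perverse constituents in each degree. The decomposition theorem shows that they are isomorphic over $k$ on every open substack of finite type. The sets of isomorphisms are torsors under the unit groups of finite-dimensional algebras. They therefore satisfy the Mittag-Leffler condition, and there is a global isomorphism. All the $\Hom$ spaces involved have weights $\geq0$, so the weight $0$ components of this isomorphism and of its inverse are again mutually inverse.
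\end{proof}

The stack $\cB$ has no counterpart over $K$. We therefore record a consequence of Corollary \ref{iso} whose main part, the identity \eqref{relation}, does not mention $\cM$. To lighten notation, a morphism of $\bP_E$ or $\bD$ and its convolution with $\cM$ are denoted by the same letter.

\begin{prop}\label{identity}
There exist $\cP,\cP_0,\cP_1\in\bP_E$, morphisms $f:\cP_0\to\delta$ and $d:\cP_0\to\cP_1$ in $\bP_E$, and morphisms
\[ \cF_1*\cP_0\xrightarrow{u'}\cF_2*\cP\xrightarrow{u}\cF_1,\qquad \cF_1*\cP_1\xrightarrow{v}\cF_1 \]
in $\bD$, such that
\begin{equation}\label{relation}
1*f=u\circ u'+v\circ(1*d).
\end{equation}
Moreover, there is a morphism $c:\cM\to\cP_0*\cM$ on $\cB$ with $fc=\id$ and $dc=0$.
\end{prop}

\begin{proof}
Let $\cF\in\bP_H$, and let $\cK$ be its $*$-direct image under $L^+H\backslash\Gr_E\to\Hk_E$. This complex is bounded and constructible, has bounded support, and satisfies $(*)$ by Lemma \ref{tate}. By smooth base change and the K\"unneth formula, $\Hom_{\cB_H}(\cM,\cF*\cM)=\Hom_\cB(\cM,\cK*\cM)$. So Lemma \ref{resolution} gives $\partial:\cR_1\to\cR_0$ in $\bP_E$ and $\epsilon:\cR_0\to\cF$ in $\bD$, with $\epsilon\partial=0$, and an exact sequence
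\begin{equation}\label{exact}
\begin{split}
\Hom_\cB(\cM,\cR_1*\cM)_0&\to\Hom_\cB(\cM,\cR_0*\cM)_0\\
&\to\Hom_{\cB_H}(\cM,\cF*\cM)_0\to0.
\end{split}
\end{equation}
Taking $\Xi=\Hom(\cQ,-)$ in the lemma, we also see that every morphism $\cQ\to\cF$ with $\cQ\in\bP_E$ is the composite of $\epsilon$ with a morphism of $\bP_E$.

Apply the surjectivity in \eqref{exact} to $\cF=\cF_2^\dagger*\cF_1$ and to $\cF=\cF_1^\dagger*\cF_2$. By adjunction we can write $b=u\circ(1*c_b)$ and $a=u_a\circ(1*c_a)$, where
\[ u:\cF_2*\cP\to\cF_1,\qquad u_a:\cF_1*\cP'\to\cF_2 \]
are morphisms of $\bD$, and $c_b:\cM\to\cP*\cM$ and $c_a:\cM\to\cP'*\cM$ are morphisms of weight $0$ on $\cB$. Put
\begin{gather*}
\cQ=\delta\oplus(\cP'*\cP),\qquad c_1=\bigl(\id,(1*c_b)c_a\bigr):\cM\to\cQ*\cM,\\
g=\bigl(\id,-u\circ(u_a*1)\bigr):\cF_1*\cQ\to\cF_1.
\end{gather*}
The equation $ba=\id$ says that $g\circ(1*c_1)=0$.

Now take $\cF=\cF_1^\dagger*\cF_1$. The adjoint of $g$ has the form $\epsilon g_0$, with $g_0:\cQ\to\cR_0$ in $\bP_E$. Since $\epsilon g_0c_1=0$, the sequence \eqref{exact} gives $c_2:\cM\to\cR_1*\cM$ with $g_0c_1=\partial c_2$. Set
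\[ \cP_0=\cQ\oplus\cR_1,\qquad\cP_1=\cR_0,\qquad d=(g_0,-\partial),\qquad c=(c_1,c_2). \]
Let $f$ be the projection to $\delta$, and let $v$ be the adjoint of $\epsilon$. Let $u'$ be the projection to $\cF_1*\cP'*\cP$ followed by $u_a*1$. Then $fc=\id$, $dc=0$, and $v\circ(1*d)=(g,0)=1*f-u\circ u'$.
\end{proof}

\section{Cohomology classes on spaces of local shtukas}\label{sec_classes}

\subsection{Passage to mixed characteristic}

The categories $\bP_G$ and $\bD$ can also be defined using the Witt vector Grassmannian of $\cO$ \cite{Zh17,BS}, or using the Beilinson--Drinfeld Grassmannian over $\Spd\cO_C$ or $\Spd C$ \cite[Chapter VI]{FS}. In the last two cases we form the complexes with $\ZZ_\ell$-coefficients, and tensor $\Hom$ spaces and cohomology groups with $\Lambda$.

\begin{lemma}\label{transfer}
All these versions of $\bP_G$ and $\bD$ are equivalent to those of \S\ref{sec_minimal}, compatibly with convolution and with the actions of Frobenius and of $W_K$. The equivalences relating $\Spd\cO_C$ to its two fibres are given by restriction. In particular, $W_K$ acts trivially on the morphisms of $\bD$ over $\Spd C$.
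\end{lemma}

\begin{proof}
A complex of bounded support on a Hecke stack over $\Spd\cO_C$ is universally locally acyclic (ULA) if and only if its restrictions to the sections defined by coweights are locally constant and perfect \cite[Proposition VI.6.5]{FS}. So $\iota^*$ preserves ULA complexes. Restriction of ULA complexes to $\Spd C$ or to $\Spd k$ is an equivalence \cite[Corollary VI.6.7]{FS}, and over $\Spd k$ one recovers the usual category on the Witt vector Hecke stack. In view of \eqref{adj}, this compares the three versions in mixed characteristic.

Next, Bando \cite{Ba} constructs an ind-projective family of affine Grassmannians over the perfect affine line over $\FF_q$, by using the ring $W_\cO(R)[[t]]/(\varpi+[x]t)$ at a point $x\in R$. Its fibres at $0$ and $1$ are the (perfected) equal characteristic Grassmannian and the Witt vector Grassmannian. The construction is functorial in the group. As in his proof of \cite[Theorem 1.1]{Ba}, restriction to a fibre preserves the $\Ext$ groups on the right of \eqref{adj}, and those of $\bP_G$. Indeed, Demazure resolutions show that the stalks and costalks of even complexes along Schubert cells have constant cohomology sheaves and commute with restriction to fibres. One then filters by Schubert cells and uses $R\Gamma(\mathbb A^1_k,\Lambda)=\Lambda$.

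All these restriction functors commute with convolution, by proper base change. They are equivariant because the families are defined over $\Spd\cO$ and $\FF_q$ respectively.
\end{proof}

We use these equivalences without further comment. In particular, Lemmas \ref{tate} and \ref{resolution} hold for Witt vector Grassmannians.

\subsection{Classes on affine Deligne--Lusztig varieties}

Let $Y$ be a Schubert variety in the Witt vector Grassmannian of $E$. Let $\inv:Y\times Y\to\Hk_E$ be the relative position map $(g,g')\mapsto g^{-1}g'$, and define
\[ L:Y\to\Hk_E,\qquad L(y)=\inv(\Fr\,y,y). \]
For $\cS\in\bP_E$, the complex $L^*\cS$ is supported on an affine Deligne--Lusztig variety. For example, $H^0(Y,L^*\delta)$ is the space of functions on $Y(\FF_q)\subset E(K)/E(\cO)$.

\begin{prop}\label{trace}
There are linear maps
\[ \Hom_\cB(\cM,\cS*\cM)\to H^0(Y,L^*\cS),\qquad c\mapsto\omega_c, \]
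natural in $\cS\in\bP_E$, such that for $\cS=\delta$ the class $\omega_{\id}$ is the restriction of $\Omega$ to $Y(\FF_q)$.
\end{prop}

\begin{proof}
We describe part of the dual of $H^0(Y,L^*\cS)$ by generators and relations, and then define $\omega_c$ as a linear form on it. Let $\Gamma$ be a jet group of $E$ through which $L^+E$ acts on $Y$, and put $\cY=\Gamma\backslash Y$. We view complexes on $\cY$ and $\cY\times\cY$ as equivariant complexes on $Y$ and $Y\times Y$, and normalize $\DD$ accordingly. Let $D_Y=\DD\Lambda$ be the dualizing complex of $Y$.

\emph{Step 1.} The map $\Gamma\times Y\to Y\times Y$, $(\gamma,y)\mapsto(\gamma\,\Fr\,y,y)$, is $\Gamma\times\Gamma$-equivariant for the action $(g_1,g_2)(\gamma,y)=(g_1\gamma\,\Fr(g_2)^{-1},g_2y)$. Let $\cJ$ be the $*$-direct image of $\Lambda\boxtimes D_Y$ under this map. It is a complex of weights $\geq0$ on $\cY\times\cY$. The quotient of $\Gamma\times Y$ by $\Gamma\times\Gamma$ is $\cY$. So for even complexes $\cQ,\cQ'$ on $\cY$,
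\begin{equation}\label{one}
\Hom(\DD\cQ\boxtimes\cQ',\cJ)=\Hom_\cY(\Fr^*\DD\cQ\otimes\cQ',D_Y)=\Hom(\cQ',\cQ),
\end{equation}
where the last step uses the Weil structure of $\DD\cQ$. Let $\mathrm{ev}_\cQ:\DD\cQ\boxtimes\cQ\to\cJ$ correspond to the identity. Replacing $\cQ$ by $\cQ\langle1\rangle$ does not change $\DD\cQ\boxtimes\cQ$, and $\mathrm{ev}_{\cQ\langle1\rangle}=q\,\mathrm{ev}_\cQ$.

The complex $\inv^*\cS$ is equivariant for the diagonal copy of $\Gamma$. Let $\cK$ be its image under the left adjoint of the functor that forgets $\Gamma\times\Gamma$-equivariance to diagonal equivariance. By Lang's theorem, the quotient of $\Gamma\times Y$ by the diagonal is $\Gamma(\FF_q)\backslash Y$. As $Y$ is proper, we obtain
\begin{equation}\label{two}
\Hom(\cK,\cJ)=\Hom_Y(L^*\cS,D_Y)^{\Gamma(\FF_q)}=\bigl(H^0(Y,L^*\cS)^{\Gamma(\FF_q)}\bigr)^*.
\end{equation}
Also $\DD\cQ\boxtimes\cQ'=R\mathcal Hom(\mathrm{pr}_1^*\cQ,\mathrm{pr}_2^!\cQ')$, so
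\begin{equation}\label{three}
\Ext^*(\cK,\DD\cQ\boxtimes\cQ')=\Ext^*(\cQ*\cS,\cQ').
\end{equation}

\emph{Step 2.} For a complex $\cX$ on $\cY\times\cY$, let $\Tr(\cX)$ be the quotient of $\bigoplus_\cQ\Hom(\cX,\DD\cQ\boxtimes\cQ)_0$, with $\cQ$ running over even complexes on $\cY$, by the relations
\begin{equation}\label{relations}
(1\boxtimes\alpha)\psi\sim(\DD\alpha\boxtimes1)\psi,\qquad\varphi\langle1\rangle\sim q\varphi.
\end{equation}
Here $\psi\in\Hom(\cX,\DD\cQ\boxtimes\cQ')_0$ and $\alpha\in\Hom(\cQ',\cQ)$, and $\varphi\langle1\rangle$ denotes $\varphi$ moved from the summand $\cQ$ to the summand $\cQ\langle1\rangle$. Composition with the $\mathrm{ev}_\cQ$ defines a natural map
\begin{equation}\label{trmap}
\Tr(\cX)\to\Hom(\cX,\cJ)_0.
\end{equation}
We claim that it is bijective for $\cX=\cK$.

Suppose first that $\cX=\DD\cR\boxtimes\cR'$ with $\cR,\cR'$ even. By the K\"unneth formula and the second relation, $\Tr(\cX)$ is spanned by the maps $\DD\alpha\boxtimes\beta$ with $\alpha:\cQ\to\cR$ and $\beta:\cR'\to\cQ$. By the first relation, $\DD\alpha\boxtimes\beta\sim1\boxtimes\alpha\beta$. So $\Hom(\cR',\cR)$ surjects onto $\Tr(\cX)$, and the composite with \eqref{trmap} is the isomorphism \eqref{one}. Thus \eqref{trmap} is bijective for all even $\cX$.

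By \eqref{three} and Lemma \ref{tate}, the complex $\DD\cK$ satisfies $(*)$. Applying Lemma \ref{resolution} with $G=E\times E$ and dualizing, we get maps $\cK\to\cX^0\to\cX^1$, with $\cX^0,\cX^1$ even, such that
\[ \Hom(\cX^1,\cJ')_0\to\Hom(\cX^0,\cJ')_0\to\Hom(\cK,\cJ')_0\to0 \]
is exact whenever $\cJ'$ has weights $\geq0$. This applies to $\cJ'=\cJ$ and to $\cJ'=\DD\cQ\boxtimes\cQ'$. Since cokernels commute with one another, $\Tr(\cX^1)\to\Tr(\cX^0)\to\Tr(\cK)\to0$ is exact as well, and the claim follows.

By \eqref{two} and \eqref{three}, an element of $H^0(Y,L^*\cS)^{\Gamma(\FF_q)}_0$ is therefore the same as a family of linear forms $\tau$ on the spaces $\Hom(\cQ*\cS,\cQ)$ such that
\begin{equation}\label{cyclic}
\tau(\alpha\circ\psi)=\tau(\psi\circ(\alpha*1)),\qquad\tau(\varphi\langle1\rangle)=q\,\tau(\varphi),
\end{equation}
for $\psi:\cQ*\cS\to\cQ'$ and $\alpha:\cQ'\to\cQ$. This identification is natural in $\cS$.

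\emph{Step 3.} Condition \eqref{cyclic} involves only the monoidal category $\bP_E$, so we may construct $\tau$ in equal characteristic. Let $N^n(\cQ)=\Hom_\cB(\cM,{}^pH^n(\cQ*\cM))$. These spaces are finite-dimensional, and almost all of them vanish. Given $c:\cM\to\cS*\cM$ and $\varphi:\cQ*\cS\to\cQ$, the endomorphism $\varphi\circ(1*c)$ of $\cQ*\cM$ acts on them. We set
\[ \tau_c(\varphi)=\sum_n(-1)^n\tr\bigl(\Fr^{-1}\circ\varphi\circ(1*c)\bigm|N^n(\cQ)\bigr). \]
The first relation in \eqref{cyclic} holds because $\alpha$ commutes with $\Fr$. The second holds because $\Fr^{-1}$ acts on $\Lambda(1)$ by $q$. Let $\omega_c$ be the class defined by $\tau_c$. It is linear in $c$ and natural in $\cS$.

It remains to compute $\omega_{\id}$, which is an $E(\cO)$-invariant function on $Y(\FF_q)$. Take $\cS=\delta$ and $\cQ=IC_\lambda$, and let $h_\lambda$ be the trace function of $IC_\lambda$. In both characteristics, $h_\lambda$ is the Hecke operator whose Satake transform is the character of highest weight $\lambda$. The image of $\id_\cQ$ in \eqref{two} is, by construction, the Lefschetz--Verdier class of the Frobenius correspondence on $\DD\cQ\cong IC_\lambda$. The local terms of Frobenius are its traces on stalks \cite[Theorem 2.1.3]{Va}. Hence
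\[ \sum_{y\in Y(\FF_q)}h_\lambda(y)\,\omega_{\id}(y)=\sum_n(-1)^n\tr\bigl(\Fr^{-1}\mid N^n(IC_\lambda)\bigr). \]
By Verdier duality $N^{-n}(IC_\lambda)$ is dual to $N^n(IC_\lambda)$, so we may replace $\Fr^{-1}$ by $\Fr$. The right side is then the coefficient of $m$ in the expansion of $h_\lambda m$ in trace functions of intersection complexes. This is $\chi(h_\lambda)$, by Proposition \ref{functions}(i). The $h_\lambda$ supported on $Y$ form a basis of the invariant functions on $Y(\FF_q)$, and $\sum_y h_\lambda(y)\Omega(y)=\chi(h_\lambda)$. Thus $\omega_{\id}=\Omega$ on $Y(\FF_q)$.
\end{proof}

\subsection{Specialization}

Fix the data of Proposition \ref{identity}, and a dominant coweight $\mu$ of $E$ which bounds the supports of $\cP_0$ and $\cP_1$. Let $\Sht\to\Spd C$ be the space of local $E$-shtukas bounded by $\mu$, with $b=1$ and level $E(\cO)$ \cite[Lecture 23]{SW}. It classifies modifications of the trivial $E$-bundle on the Fargues--Fontaine curve that are bounded by $\mu$ and geometrically trivial, together with an $E(\cO)$-lattice in the resulting $E(K)$-torsor. It maps to the local Hecke stack, and we denote the pullback of $\cS\in\bP_E$ again by $\cS$. The support of $\delta$ is the locus of trivial modifications, which is the discrete set $E(K)/E(\cO)$.

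\begin{prop}\label{class}
For every quasi-compact open $U\subset\Sht$ there is a class $\omega\in H^0(U,\cP_0)$ such that $d\omega=0$ and $f\omega$ is the restriction of $\Omega$ to $U\cap E(K)/E(\cO)$.
\end{prop}

\begin{proof}
Let $\Sht^{\mathrm{int}}\to\Spd\cO_C$ be the integral model \cite[Lecture 25]{SW}. The map to the local Hecke stack extends to it, by sending a shtuka $\cE$ to the completion of the pair $(\mathrm{Frob}^*\cE,\cE)$ along the leg. We use the following results of Gleason \cite[Theorem 2, Proposition 2.30]{Gl}, applied to the restriction of scalars of $E$ to $\ZZ_p$. A map from an affinoid perfectoid $\Spa(R,R^+)$ to $\Sht^{\mathrm{int}}$ extends v-locally to $\Spd R^+$, and such an extension is unique. The reduced locus of $\Sht^{\mathrm{int}}$ is the affine Deligne--Lusztig variety $X_{\leq\mu}(1)$ in the Witt vector Grassmannian. On this locus the map to the Hecke stack is $L$.

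Choose a v-hypercover $S_\bullet\to U$ by affinoid perfectoids $S_n=\Spa(R_n,R_n^+)$ such that $S_0\to\Sht^{\mathrm{int}}$ extends to $\Spd R_0^+$. By uniqueness we obtain a map $\Spd R^+_\bullet\to\Sht^{\mathrm{int}}$. Put $\overline R_n=R_n^+/R_n^{\circ\circ}$. Since $\Spec\overline R_0$ is quasi-compact, the reduction $\Spec\overline R_\bullet\to X_{\leq\mu}(1)$ lands in some Schubert variety $Y$. For $\cS\in\{\delta,\cP_0,\cP_1\}$ we have pullback maps, natural in $\cS$,
\[ R\Gamma(Y,L^*\cS)\to R\Gamma(\Spd\overline R_\bullet,\cS)\xleftarrow{\ \sim\ }R\Gamma(\Spd R^+_\bullet,\cS)\to R\Gamma(S_\bullet,\cS). \]
The middle arrow is an isomorphism because a bounded \'etale complex on $\Spd R^+$ which is extended by zero from $\Spa(R,R^+)$ has no cohomology \cite[Theorem IV.5.3, Remark V.4.3]{FS}. (We apply this with $\ZZ/\ell^m$-coefficients and pass to the limit.) By descent, the last term is $R\Gamma(U,\cS)$.

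We thus have natural maps $H^0(Y,L^*\cS)\to H^0(U,\cS)$. For $\cS=\delta$ this map is restriction of functions, since the locus of trivial modifications in $\Sht^{\mathrm{int}}$ is $E(K)/E(\cO)\times\Spd\cO_C$. Let $\omega$ be the image of $\omega_c$, with $c$ as in Proposition \ref{identity}. By Proposition \ref{trace}, $d\omega_c=\omega_{dc}=0$ and $f\omega_c=\omega_{\id}=\Omega$.
\end{proof}

\section{Excursion operators and the theta correspondence}\label{sec_theta}

For a split group $G$, put $D(G)=D_{\mathrm{lis}}(\Bun_G,\Lambda)$. We identify it with the corresponding category on $\Bun_G\times\Spd C$ \cite[Proposition VII.7.3]{FS}. For $X\in D(G)$, let $X|_1$ denote the restriction to the open stratum of the trivial bundle, viewed as a complex of smooth representations of $G(K)$.

Perfect complexes on the stack of parameters $Z^1(W_K,\widehat G)/\widehat G$ act on $D(G)$ \cite[Theorem X.0.1]{FS}. The vector bundle attached to a representation $V$ of $\widehat G$, with its tautological action of $W_K$, acts as the Hecke operator $T_V$ with its action of $W_K$. In particular the ring $\cZ_G$ of functions on this stack maps to the centre of $D(G)$, and to the Bernstein centre of $G(K)$. By definition, it acts on an irreducible representation $\pi$ through evaluation at $\LFS(\pi)$.

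We recall how the Hecke operators are constructed \cite[\S\S VII.4, VII.5, IX.2]{FS}. If $\mathrm{pr}_1,\mathrm{pr}_2$ are the projections from the global Hecke stack, a ULA complex $\cS$ on the local Hecke stack defines the functor
\[ T_\cS(X)=\mathrm{pr}_{2\natural}(\mathrm{pr}_1^*X\otimes\cS^\vee). \]
Here $\cS^\vee$ is the solid dual and $\mathrm{pr}_{2\natural}$ is relative homology, the left adjoint of $\mathrm{pr}_2^*$. Thus $T_\cS$ is \emph{contravariant} in $\cS$. As $IC_\lambda$ is Verdier self-dual, $T_{IC_\lambda}$ is the Hecke operator of highest weight $\lambda$.

The same formula, applied to the pullback of the Hecke stack of $E$ along $\iota:\Bun_H\to\Bun_E$, defines a functor $T_\cX$ for $\cX\in\bD$. Relative homology satisfies base change and the projection formula, and the solid dual turns proper direct images into relative homology. So, just as for a single group,
\[ T_{\cF*\cP}\cong T_\cF\circ\iota^*\circ T_\cP:D(E)\to D(H), \]
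naturally in $\cF\in\bP_H$ and $\cP\in\bP_E$. The group $W_K$ acts diagonally on the right side. By Lemma \ref{transfer}, every morphism of $\bD$ induces a natural transformation which commutes with each element of $W_K$.

Let $A\in D(E)$ be the extension by zero of the representation $\Lambda[E(K)/E(\cO)]$. Let $B$ be the cone of $T_d:T_{\cP_1}A\to T_{\cP_0}A$, and let
\[ \eta:A\xrightarrow{T_f}T_{\cP_0}A\to B. \]

\begin{lemma}\label{kernel}
The kernel of $\eta:\Lambda[E(K)/E(\cO)]\to H^0(B|_1)$ is contained in the kernel of the surjection $\Lambda[E(K)/E(\cO)]\to\Pi$, $g\mapsto gv_0$.
\end{lemma}

\begin{proof}
For $U\subset\Sht$ open, write $H_0(U,\cS^\vee)$ for the degree $0$ part of the relative homology of $\cS^\vee$ along $U\to\Spd C$. A class in $H^0(U,\cS)$ gives a map $\cS^\vee\to\Lambda$ on $U$, and hence a linear form on $H_0(U,\cS^\vee)$. This pairing is natural in $\cS$. The sheaf $A$ is the relative homology of $[*/E(\cO)]\to\Bun_E$. By base change, $H^0(T_\cS A|_1)=H_0(\Sht,\cS^\vee)$ for $\cS\in\{\delta,\cP_0,\cP_1\}$, and this is the direct limit of the $H_0(U,\cS^\vee)$ over quasi-compact $U$.

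Let $x=\sum x_g\,g$ lie in the kernel of $\eta$. Then $T_fx=T_dy$ for some $y\in H_0(\Sht,\cP_1^\vee)$. Both $x$ and $y$ are defined on some quasi-compact $U$ on which this equation already holds. Pairing with the class $\omega$ of Proposition \ref{class} gives
\[ \sum_gx_g\,\Omega(g)=\langle x,f\omega\rangle=\langle y,d\omega\rangle=0. \]
So the image of $\ker\eta$ in $\Pi$ is a subrepresentation annihilated by $v_0^\vee$. It is zero because $\Pi$ is irreducible.
\end{proof}

\begin{thm}\label{theta}
Let $\pi\boxtimes\sigma$ be an irreducible subquotient of the restriction of $\Pi$ to $G_2(K)\times Sp(6,K)$. Then every irreducible constituent of either of the representations
\[ r_7\circ\LFS(\pi),\qquad\std\circ\LFS(\sigma) \]
of $W_K$ is the twist of a constituent of the other by an integral power of $|\cdot|$.
\end{thm}

\begin{proof}
Put $\phi=\LFS(\pi\boxtimes\sigma)$. The order of $V_1,V_2$ was arbitrary. So suppose, for a contradiction, that some constituent $\varrho$ of $V_1\circ\phi$ occurs in no $(V_2\circ\phi)\otimes|\cdot|^n$ with $n\in\ZZ$.

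Apply the functor $\cX\mapsto T_\cX A$ to \eqref{relation}, and compose with the map to $T_{V_1}\iota^*B$. The term involving $d$ becomes zero. Hence $T_{V_1}\iota^*(\eta)$ factors through
\[ T_u:T_{V_1}\iota^*A\to T_{V_2}\iota^*T_\cP A. \]
The ring $\cZ=\cZ_H\otimes\cZ_E$ acts on both sides, with $\cZ_H$ acting through the centre of $D(H)$ and $\cZ_E$ through endomorphisms of $A$. The map $T_u$ is linear over the group ring $\cZ[W_K]$.

The functor $T_\cP$ is a finite sum of functors $T_V\langle n\rangle$. By Fact \ref{minimal}(i), each $V\circ\LFS(\Pi)$ is a sum of integral powers of $|\cdot|$. Thus $\varrho$ occurs in none of the corresponding representations
\begin{equation}\label{middle}
(V_2\circ\phi)\otimes(V\circ\LFS(\Pi))(n).
\end{equation}
These are semisimple and finite in number. By the Jacobson density theorem, there is $r\in\Lambda[W_K]$ which acts as zero on each of them, and acts on $V_1\circ\phi$ as the projector onto the $\varrho$-isotypic part.

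Let $Q\in\cZ[X]$ be the product of the characteristic polynomials of $r$ on the vector bundles $V_2\boxtimes V(n)$ over the product of the two stacks of parameters. By the Cayley--Hamilton theorem, $Q(r)$ annihilates $T_{V_2}\iota^*T_\cP A$. Therefore $T_u\circ Q(r)=0$, and so
\begin{equation}\label{vanish}
T_{V_1}\iota^*(\eta)\circ Q(r)=0.
\end{equation}
Let $z\in\cZ$ be the trace of $Q(r)$ on the vector bundle $V_1$. It acts on $\iota^*A$ as the composite
\[ \iota^*A\to T_{V_1^*}T_{V_1}\iota^*A\xrightarrow{T_{V_1^*}(Q(r))}T_{V_1^*}T_{V_1}\iota^*A\to\iota^*A. \]
The last arrow is a natural transformation, so \eqref{vanish} gives $\iota^*(\eta)\circ z=0$.

Restrict this equation to the trivial bundle. By Lemma \ref{kernel}, $z$ annihilates $\Pi$, and hence it annihilates $\pi\boxtimes\sigma$. This means that $z$ vanishes at the point $(\phi,\LFS(\Pi))$. But $r$ acts as zero on the representations \eqref{middle}, so $Q$ specializes at this point to a power of $X$. The value of $z$ is then the trace of a non-zero projector, which is a positive integer. This is a contradiction.
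\end{proof}

\section{Parameters of theta lifts to $PGSp(6)$}\label{sec_sp6}

To use Theorem \ref{theta} we must know the Fargues--Scholze parameter on the symplectic side. Shimura varieties see its composite with the spin representation, and for parameters that come from $G_2$ this is enough. Let $R:G_2\to Spin(7)$ be the natural embedding, so that $\spin\circ R=1\oplus r_7$ and $\std\circ R=r_7$.

\begin{prop}\label{sp6}
Let $\phi:W_K\to G_2(\CC)$ be a parameter with finite image such that $1\oplus r_7\circ\phi$ is multiplicity free. Let $\sigma$ be a supercuspidal representation of $PGSp(6,K)$ whose restriction to $Sp(6,K)$ has $L$-parameter $r_7\circ\phi$ in the sense of Arthur \cite{A}. Then $\std\circ\LFS(\sigma)\cong r_7\circ\phi$.
\end{prop}

\begin{proof}
Choose a totally real field $F\neq\QQ$, a place $v$ with $F_v\cong K$, and a finite place $v'\nmid p\ell$. By \cite{Cl} there is a cuspidal automorphic representation $\Sigma$ of $PGSp(6)$ over $F$, cohomological for trivial coefficients, with $\Sigma_v\cong\sigma$ and $\Sigma_{v'}$ Steinberg. We use three results about $\Sigma$.
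\begin{enumerate}
\item By \cite[Theorems A and 2.4]{KS}, after a Tate twist there is a Galois representation $\rho:\operatorname{Gal}(\overline F/F)\to Spin(7,\Lambda)$ attached to $\Sigma$. Its projection to $SO(7)$ is compatible, up to semisimplification, with Arthur's parameters at all finite places not dividing $\ell$.
\item Kret and Shin \cite[\S\S 6--8]{KS} construct an inner form of $GSp(6)_F$ which is split at all finite places other than $v'$, and compact modulo centre at all but one real place. Its Shimura variety is compact, of abelian type, and has reflex field $F$. Consider the part of its cohomology coming from automorphic representations that agree with $\Sigma$ at all finite places other than $v'$. They show that its semisimplification contains a Tate twist of $\spin\circ\rho$.
\item By \cite[Theorem II]{DHKZ1}, as extended to abelian type in \cite{DHKZ2} (see \S 1.4 there), every irreducible $W_{F_v}$-subquotient of this part of the cohomology occurs in a fixed Tate twist of $\spin\circ\LFS(\Sigma_v)$.
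\end{enumerate}
By (i), the semisimplification of $\rho|_{W_K}$ is $(R\circ\phi)\otimes\xi$, for a character $\xi$ with values in the centre $\{\pm1\}$ of $Spin(7)$. By (ii) and (iii), there is an $n$ such that every constituent of $(1\oplus r_7\circ\phi)\otimes\xi|\cdot|^n$ occurs in $\spin\circ\LFS(\sigma)$. The former representation is multiplicity free, and both have dimension $8$, so they are isomorphic. Comparing determinants gives $n=0$.

It follows that $\spin\circ(\LFS(\sigma)\otimes\xi)\cong1\oplus r_7\circ\phi$. The trivial representation occurs exactly once, so the fixed line is not isotropic. The stabilizer of a non-isotropic spinor is conjugate to $R(G_2)$. Hence $\LFS(\sigma)\otimes\xi$ is conjugate to $R\circ\phi'$ for some $\phi'$, and $r_7\circ\phi'\cong r_7\circ\phi$. Composing with $\std$ gives the result.
\end{proof}

\section{Comparison of the parameterizations}\label{sec_comparison}

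We collect the properties of $\LGS$ that we need. For a parameter $\phi$, let $S_\phi$ be the component group of its centralizer.

\begin{fact}\label{GS}
\begin{enumerate}
\item \textup{(\cite[Main Theorem]{GS23b})} The map $\LGS$ is surjective with finite fibres. Discrete series representations have discrete parameters, and the fibre over a discrete parameter contains exactly one generic representation.
\item \textup{(\cite[\S 3.5]{GS23a}, \cite[\S 3.3]{GS23b})} If $\pi$ is not supercuspidal, then $\LGS(\pi)^{ss}$ is obtained from the cuspidal support of $\pi$ by the local Langlands correspondence for $GL(1)^2$ or $GL(2)$.
\item \textup{(\cite{GS23a,GS23b})} If $\pi$ is generic, the minimal representation has a unique irreducible quotient of the form $\pi\boxtimes\theta(\pi)$ under $G_2(K)\times PGSp(6,K)$. Arthur's parameter of $\theta(\pi)|_{Sp(6,K)}$ is $r_7\circ\LGS(\pi)$.
\item \textup{(\cite{Ta})} If $\phi$ is discrete, there is a bijection $\pi\mapsto\rho_\pi$ from $\LGS^{-1}(\phi)$ to $\operatorname{Irr}(S_\phi)$ with the following property. The virtual character $\Theta_s=\sum_\pi\tr\rho_\pi(s)\,\Theta_\pi$ is stable for $s=1$, and is a transfer from a proper elliptic endoscopic group for $s\neq1$.
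\end{enumerate}
\end{fact}

\begin{prop}\label{generic}
If $\pi$ is generic and supercuspidal, then $\LFS(\pi)=\cL_g(\pi)=\LGS(\pi)$.
\end{prop}

\begin{proof}
Put $\phi=\cL_g(\pi)$. This parameter is irreducible, so it has finite image and finite centralizer. By the dichotomy of \cite{SWe} and the construction in \cite[\S 1]{HKT}, one of the following holds.
\begin{itemize}
\item[(a)] $\theta(\pi)$ is a constituent of the representation induced from a supercuspidal representation of $PGL(3,K)$, viewed on the Siegel Levi subgroup. If the latter has parameter $\tau$, then $r_7\circ\phi=\tau\oplus1\oplus\tau^\vee$.
\item[(b)] $\theta(\pi)$ is generic and supercuspidal. Then $r_7\circ\phi$ is the parameter of the lift \cite{CKPS} of $\theta(\pi)|_{Sp(6,K)}$ to $GL(7)$, and is a sum of pairwise distinct self-dual irreducible representations.
\end{itemize}
In both cases $r_7\circ\phi$ is Arthur's parameter of $\theta(\pi)|_{Sp(6,K)}$. In case (a) this is compatibility with parabolic induction. In case (b), embed a generic constituent in a globally generic cuspidal representation. The two global lifts to $GL(7)$ agree by strong multiplicity one, and each is compatible with the corresponding local lift. A parameter for $G_2$ is determined by its composite with $r_7$ \cite{Gr}, so $\phi=\LGS(\pi)$ by Fact \ref{GS}(iii).

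Let $\sigma$ be an irreducible constituent of $\theta(\pi)|_{Sp(6,K)}$. We claim that $\std\circ\LFS(\sigma)\cong r_7\circ\phi$. In case (a) this follows from the compatibility of $\LFS$ with parabolic induction. In case (b), $r_7\circ\phi$ does not contain the trivial representation. Otherwise $\phi$ would factor through $SL(3)$, and $r_7\circ\phi$ would have the form $\tau\oplus1\oplus\tau^\vee$, which is not a sum of distinct self-dual irreducible representations. So Proposition \ref{sp6} applies and proves the claim.

Write $\LFS(\pi)(w)=\phi_0(w)|w|^x$, where $\phi_0$ is bounded and $x\in\operatorname{Lie}G_2(\CC)$ is a semisimple element with real eigenvalues that is fixed by $\phi_0$. (This is the polar decomposition of the image of a Frobenius element, a power of which centralizes the whole image.) By Theorem \ref{theta}, $r_7\circ\phi_0$ and $r_7\circ\phi$ have the same set of irreducible constituents.

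If $r_7\circ\phi$ is multiplicity free, the two representations are isomorphic, since they have the same dimension. Otherwise we are in case (a) with $\tau\cong\tau^\vee$, and the only other possibility is $r_7\circ\phi_0\cong\tau\oplus1^{\oplus4}$. This cannot occur: a semisimple element of $G_2$ has eigenvalues $1,\alpha^{\pm1},\beta^{\pm1},(\alpha\beta)^{\pm1}$, so it is trivial as soon as four of them equal $1$. Thus $\phi_0$ is conjugate to $\phi$, by \cite{Gr}. Since the centralizer of $\phi$ is finite, $x=0$.
\end{proof}

\begin{lemma}\label{packets}
If $\phi$ is discrete, then $\LFS$ is constant on $\LGS^{-1}(\phi)$.
\end{lemma}

\begin{proof}
As $s$ runs over the conjugacy classes of $S_\phi$, the $\Theta_s$ form a basis of the span of the characters of the packet. For $s\neq1$, the sum of $\Theta_s$ over the conjugacy classes in a strongly regular elliptic stable class is zero, by Fact \ref{GS}(iv). Discrete series characters are linearly independent on the elliptic set. So the only stable elements of this span are the multiples of $\Theta_1$.

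By Hansen's theorem \cite[Theorem 1.1]{Han}, the action of any $z\in\cZ_{G_2}$ preserves stable virtual characters. Hence $z\Theta_1$ is a multiple of $\Theta_1$. Every member of the packet occurs in $\Theta_1$, so $z$ acts on all of them by the same scalar.
\end{proof}

\begin{thm}\label{main}
Let $K$ be a finite extension of $\QQ_p$. For every irreducible smooth representation $\pi$ of $G_2(K)$,
\[ \LFS(\pi)=\LGS(\pi)^{ss}. \]
\end{thm}

\begin{proof}
If $\pi$ is not supercuspidal, this follows from Fact \ref{GS}(ii) and the compatibility of $\LFS$ with parabolic induction. If $\pi$ is supercuspidal, its parameter is discrete, and by Lemma \ref{packets} we may replace $\pi$ by the generic member of its packet. That representation is either not supercuspidal or covered by Proposition \ref{generic}.
\end{proof}

\begin{corollary}\label{fibres}
The Fargues--Scholze map for $G_2(K)$ is surjective onto the set of semisimple parameters, and has finite fibres. The fibre over an irreducible parameter $\phi$ is in bijection with $\operatorname{Irr}(S_\phi)$ and consists of supercuspidal representations, exactly one of which is generic. The restriction of $\LFS$ to generic supercuspidal representations is the bijection $\cL_g:\cA^0_g(G_2,K)\to\cG^0(G_2,K)$.
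\end{corollary}

\begin{proof}
Only finitely many $L$-parameters have a given semisimplification, and only one does when the semisimplification is irreducible. A representation with irreducible Fargues--Scholze parameter is supercuspidal, by compatibility with parabolic induction. Now apply Theorem \ref{main}, Fact \ref{GS} and Proposition \ref{generic}.
\end{proof}

\section{Final remarks}

Suppose that $\phi$ is irreducible and $S_\phi=1$, and let $\pi=\cL_g^{-1}(\phi)$. The connected component of $\phi$ in the stack of parameters is then a point. By Corollary \ref{fibres} and \cite[\S X.2]{FS}, the extension by zero of $\pi$ to $\Bun_{G_2}$ is a Hecke eigensheaf with eigenvalue $\phi$. In particular $\pi\boxtimes(r_7\circ\phi)$ is realized in the cohomology of local $G_2$-shtukas. This applies whenever $r_7\circ\phi$ is irreducible, which happens only for $p=2$.

When $S_\phi\neq1$, the spectral action also makes the representations of $S_\phi$ act on sheaves with parameter $\phi$. We have not compared this action with the labelling $\pi\mapsto\rho_\pi$ of \cite{Ta}. We also make no claim here about local fields of positive characteristic.

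\begin{thebibliography}{DHKZ2}

\bibitem[A]{A} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.

\bibitem[Ba]{Ba} K. Bando, \emph{Derived Satake category and affine Hecke category in mixed characteristics}, arXiv:2310.16244.

\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

\bibitem[Cl]{Cl} L. Clozel, \emph{On limit multiplicities of discrete series representations in spaces of automorphic forms}, Invent. Math. 83 (1986).

\bibitem[CKPS]{CKPS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES 99 (2004).

\bibitem[CF]{CF} S. Cotner and T. Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

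\bibitem[DHKZ1]{DHKZ1} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[DHKZ2]{DHKZ2} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GS05]{GS05} W. T. Gan and G. Savin, \emph{On minimal representations: definitions and properties}, Represent. Theory 9 (2005).

\bibitem[GS23a]{GS23a} W. T. Gan and G. Savin, \emph{Howe duality and dichotomy for exceptional theta correspondences}, Invent. Math. 232 (2023).

\bibitem[GS23b]{GS23b} W. T. Gan and G. Savin, \emph{The local Langlands conjecture for $G_2$}, Forum Math. Pi 11 (2023).

\bibitem[Gl]{Gl} I. Gleason, \emph{On the geometric connected components of moduli spaces of $p$-adic shtukas and local Shimura varieties}, arXiv:2107.03579.

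\bibitem[Gr]{Gr} R. Griess, \emph{Basic conjugacy theorems for $G_2$}, Invent. Math. 121 (1995).

\bibitem[Ham]{Ham} L. Hamann, \emph{Compatibility of the Fargues--Scholze and Gan--Takeda local Langlands}, arXiv:2109.01210.

\bibitem[Han]{Han} D. Hansen, \emph{Excursion operators and the stable Bernstein center}, preprint, 2026.

\bibitem[HKT]{HKT} M. Harris, C. Khare and J. Thorne, \emph{A local Langlands parameterization for generic supercuspidal representations of $p$-adic $G_2$}, with an appendix by G. Savin, arXiv:1909.05933.

\bibitem[IP]{IP} A. Ichino and K. Prasanna, \emph{Hodge classes and the Jacquet--Langlands correspondence}, Forum Math. Pi 11 (2023).

\bibitem[KS]{KS} A. Kret and S. W. Shin, \emph{Galois representations for general symplectic groups}, J. Eur. Math. Soc. 25 (2023).

\bibitem[LL]{LL} V. Lafforgue and S. Lysenko, \emph{Geometrizing the minimal representations of even orthogonal groups}, Represent. Theory 17 (2013).

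\bibitem[Lu]{Lu} G. Lusztig, \emph{Some examples of square integrable representations of semisimple $p$-adic groups}, Trans. Amer. Math. Soc. 277 (1983).

\bibitem[Ly]{Ly} S. Lysenko, \emph{Geometric theta-lifting for the dual pair $SO_{2m}$, $Sp_{2n}$}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[Sa]{Sa} G. Savin, \emph{Dual pair $G_J\times PGL_2$}, Invent. Math. 118 (1994).

\bibitem[SWe]{SWe} G. Savin and M. Weissman, \emph{Dichotomy for generic supercuspidal representations of $G_2$}, Compos. Math. 147 (2011).

\bibitem[SWo]{SWo} G. Savin and M. Woodbury, \emph{Matching of Hecke operators for exceptional dual pair correspondences}, J. Number Theory 146 (2015).

\bibitem[SW]{SW} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, 2020.

\bibitem[Sun]{Sun} S. Sun, \emph{Decomposition theorem for perverse sheaves on Artin stacks over finite fields}, Duke Math. J. 161 (2012).

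\bibitem[Ta]{Ta} Y. Takanashi, \emph{Endoscopic description of the local Langlands correspondence for $G_2$}, arXiv:2609.19439.

\bibitem[Va]{Va} Y. Varshavsky, \emph{Lefschetz--Verdier trace formula and a generalization of a theorem of Fujiwara}, Geom. Funct. Anal. 17 (2007).

\bibitem[Yun]{Yun} Z. Yun, \emph{Weights of mixed tilting sheaves and geometric Ringel duality}, Selecta Math. 14 (2009).

\bibitem[Zh17]{Zh17} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).

\bibitem[Zh25]{Zh25} X. Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.

\end{thebibliography}

\end{document}
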